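\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathscr A}
\newcommand{\D}{\mathcal D}
\newcommand{\Dh}{\widehat{\mathcal D}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Lb}{\mathbb L}
\newcommand{\Ub}{\mathbb U}
\newcommand{\Tb}{\mathbb T}
\newcommand{\Kb}{\mathbb K}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Pm}{\mathrm P}
\newcommand{\Qm}{\mathrm Q}
\newcommand{\Ts}{\mathsf T}
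\newcommand{\eb}{\mathbf e}
\newcommand{\rr}{\mathfrak r}
\newcommand{\St}{\mathrm{St}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\la}{\lambda}
\newcommand{\ha}[1]{\langle #1\rangle}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Frac}{Frac}

\title[Coulomb branches of cotangent type and cluster varieties]{$K$-theoretic Coulomb branches of all gauge theories of cotangent type and cluster varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected reductive group, $N$ a finite-dimensional representation, and $F$ a torus of flavor symmetries. We prove that the quantized $K$-theoretic Coulomb branch algebra of $(G,F,N)$ is the quantum upper bound of an explicit family of vectors, built from the simple roots of $G$ and the antidominant weights of $N$. If the family is linearly independent, this is the universally Laurent algebra of a cluster seed. In general it is a central quotient of such an algebra. Schrader and Shapiro treated quivers without 1-cycles. The new cases include all quivers with 1-cycles and the pure gauge theory of every connected reductive group.
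\end{abstract}

\maketitle

\section{Introduction}

Braverman, Finkelberg and Nakajima \cite{BFN18} attach to a connected complex reductive group $G$ and a finite-dimensional representation $N$ a space $\mathscr R_{G,N}$ lying over the affine Grassmannian of $G$. Suppose a torus $F$ acts on $N$ and commutes with $G$. Convolution then turns
$$
K_{(G\times F)[[z]]\rtimes\widetilde\C^\times}(\mathscr R_{G,N})
$$
into an associative algebra $\A_{G,F,N}$, the \emph{quantized $K$-theoretic Coulomb branch}. In physics it is the algebra of line defects of a $4d$ $\mathcal N=2$ gauge theory. In line with \cite{GMN13}, Gaiotto conjectured that these algebras carry cluster structures; see the introduction of \cite{SS}.

Cautis and Williams \cite{CW19} proved this for $G=GL_n$ and $N=0$, and proposed a seed for other simple groups in their Conjecture 1.10. Dumanski \cite{Dum} later realized cluster relations of that conjecture by exact sequences. The most general result we know is due to Schrader and Shapiro \cite[Theorem 5.13]{SS}: for a quiver gauge theory \emph{without 1-cycles}, the Coulomb branch is the universally Laurent algebra of an explicit seed. Liu \cite{Liu} has built on their theorem to obtain categorifications for certain star-shaped quivers. For adjoint matter in rank one, cluster charts come from the once-punctured torus; see for instance \cite{GL}.

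In this article we remove the restrictions on both $G$ and $N$. Let $T\subset G$ be a maximal torus, and let $\chi_1,\dots,\chi_m$ be those weights of $T\times F$ in $N$ whose restriction to $T$ is nonzero and antidominant, listed with multiplicity. The direct sum of the character lattice of $T\times F$ and the cocharacter lattice of $T$ has a natural skew form. In it we consider the family $\Pi$ of vectors
$$
(0,-\alpha_i^\vee),\qquad(\alpha_i,\alpha_i^\vee),\qquad(\chi_j,0),
$$
where $\alpha_i$ runs over the simple roots. Our main result, Theorem \ref{thm:main}, says the following for \emph{every} triple $(G,F,N)$.
\begin{enumerate}
\item $\A_{G,F,N}$ is isomorphic to the quantum upper bound of $\Pi$. This is the algebra of Laurent polynomials that stay Laurent after one mutation, where parallel vectors are mutated together.
\item If $\Pi$ is linearly independent, $\A_{G,F,N}$ is the universally Laurent algebra of the seed $\Pi$.
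\item In general, adding a central parameter to each $\chi_j$ gives a seed $\widetilde\Pi$. Its universally Laurent algebra is free over the ring of these parameters, and setting them equal to $1$ gives $\A_{G,F,N}$.
\end{enumerate}
The isomorphism is defined over $\Z[q^{\pm1}]$, with $q^{1/2}$ adjoined for groups such as $PGL_2$. Case (2) covers all quivers with their full flavor torus, 1-cycles included, and all pure gauge theories. For a general representation the lowest weights are not enough: one needs a vector for each Weyl orbit of nonzero weights (Example \ref{ex:cubic}). We make no claim about generation by cluster variables or about monoidal categorification.

As in \cite{SS}, we embed the Coulomb branch into that of the pure theory and apply a Whittaker transform. Two steps of their proof are not available here: the description of the pure $GL_n$ theory by generators, and the Baxter operators, which are attached to arrows between distinct nodes. We instead realize the transform as conjugation by one formal series $\Kc$, which diagonalizes the classes of spherical Schubert varieties. The pure theory is then handled by an adjointness argument and two computations in rank one. The matter is handled by the observation that $\Kc$ is supported in a half-space on which the matter mutations impose no condition.

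For the pure theory the closest earlier work is that of Kato \cite{Kat}. He uses semi-infinite flag manifolds to embed $K_{G\times\C^\times}(\mathrm{Gr}_G)$, with complex coefficients, into the corresponding algebras for Levi subgroups, and in particular into a quantum torus. Our embedding is of the same kind. We construct it independently and integrally, and we determine its image. The triangularity and adjointness arguments of Section \ref{sec:pure} are $t=0$ versions of standard ones in Macdonald--Cherednik theory \cite{Mac03}. Descriptions of Coulomb branches by vanishing conditions appear in \cite{Tel21}, \cite[Proposition 2.10]{SS} and \cite{Kly}, and the elements of Section \ref{sec:basis} are modelled on the path elements of Webster \cite{Web}.

\subsection*{Notations.}
We write $\Pm$ and $\Pm^\vee$ for the character and cocharacter lattices of $T$, and $\Pm_F$ for the character lattice of $F$. A character of $T\times F$ is paired with coweights, and called (anti)dominant, through its restriction to $T$. The Weyl group is $W$, its longest element is $\sigma_0$, and $\St_\mu\subset W$ is the stabilizer of $\mu$. The cones $\Qm_+$ and $\Qm^\vee_+$ spanned by the simple roots and coroots define the dominance orders. We abbreviate $\la_i=\ha{\la,\alpha_i^\vee}$ and $\la^*=-\sigma_0\la$.

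Fix $\rho\in\frac12\Pm$ with all $\rho_i=1$. The ground ring is $\Bbbk=\Z[q^{\pm1}]$ if $\rho\in\Pm$, and $\Bbbk=\Z[q^{\pm1/2}]$ otherwise. For products of general linear groups we choose $\rho\in\Pm$. Coulomb branch algebras are always taken with scalars extended to $\Bbbk$.

\section{Coulomb branches and Demazure operators}

\subsection{Localization.}
We follow the conventions of \cite{SS}: $q$ is the character of the double cover $\widetilde\C^\times$ of the loop rotation torus, and $z^kN$ has weight $q^{2k+1}$. Let $R=\Bbbk[\Pm\oplus\Pm_F]$, with basis $w_\chi$. Let $R_\loc$ be its localization at the elements $1-q^{2k}w_\alpha$, where $\alpha$ is a root and $k\in\Z$. Denote by $\D$ and $\D_\loc$ the rings of finite sums
$$
A=\sum_{\nu\in\Pm^\vee}h_\nu D_\nu,\qquad D_\nu w_\chi=q^{2\ha{\chi,\nu}}w_\chi D_\nu,
$$
with coefficients in $R$ and $R_\loc$ respectively. The \emph{support} of $A$ is the set of $\nu$ with $h_\nu\ne0$. For dominant $\mu$, arbitrary $\nu$, and a finite multiset $S$ of characters of $T\times F$, put
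$$
d_\mu=\prod_{\alpha>0}\prod_{k=0}^{\ha{\alpha,\mu}-1}(1-q^{-2k}w_{-\alpha}),\qquad
E^S_\nu=\prod_{\chi\in S}\prod_{k=1}^{-\ha{\chi,\nu}}(1-q^{2k-1}w_{-\chi}).
$$
Empty products equal $1$. We say that $A$ has \emph{type $\mu$} if its support lies in $\{\nu\le\mu\}$, and then call $d_\mu h_\mu$ its \emph{symbol}. Let $S(N)$ be the multiset of weights of $N$ that are nontrivial on $T$.

The geometric input that we need is the following standard statement. See \cite[Sections 4, 5, 6(i) and Remark 3.9(3)]{BFN18}, and \cite[Section 8]{FT19} or \cite[Section 2.3]{SS} for the formulas in $K$-theory.

\begin{prop}\label{prop:bfn}
Localization embeds $\A_{G,F,N}$ as a $\Bbbk[\Pm_F]$-subalgebra of $\D_\loc^W$, compatibly with restriction to subtori of $F$. With $S=S(N)$, the image has these properties.
\begin{enumerate}
\item It lies in $\A_{G,F,0}$, and its elements satisfy $h_\nu\in E^S_\nu R_\loc$ for all $\nu$.
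\item If $\mu$ is maximal in the support of one of its elements, then $\mu$ is dominant and $d_\mu h_\mu\in E^S_\mu R^{\St_\mu}$.
\item For dominant $\mu$, each element of $E^S_\mu R^{\St_\mu}$ is the symbol of an element of type $\mu$ in the image.
\end{enumerate}
\end{prop}

We recall where these come from. The factor $E^S_\nu$ is the Euler class of $z^\nu N[[z]]/(z^\nu N[[z]]\cap N[[z]])$, which arises on restricting to the zero section; this gives (1). Parts (2) and (3) come from the stratification by the orbits $\mathrm{Gr}^\mu$. The part of $\mathscr R_{G,N}$ over $\mathrm{Gr}^\mu$ is a vector bundle with $K$-group $R^{\St_\mu}$, and $d_\mu$ is the Euler class of the tangent space of $\mathrm{Gr}^\mu$ at $z^\mu$.

\begin{lemma}\label{lem:compare}
Let $\mathscr B_1\subset\mathscr B_2$ be additive subgroups of $\D_\loc$. Suppose that whenever $\mu$ is maximal in the support of some $B\in\mathscr B_2$, the coweight $\mu$ is dominant and $\mathscr B_1$ contains an element of type $\mu$ with the same coefficient of $D_\mu$ as $B$. Then $\mathscr B_1=\mathscr B_2$.
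\end{lemma}

\begin{proof}
Only finitely many dominant coweights lie below some element of the support of $B$. Subtracting the given element of $\mathscr B_1$ lowers their number.
\end{proof}

Call a character $\chi$ of $T\times F$ \emph{exceptional} if it is an odd multiple of $\alpha/2$ for some root $\alpha$. In that case $\chi$ is trivial on $F$ and $\alpha\in2\Pm$.

\begin{lemma}\label{lem:coprime}
If $\chi$ and $\chi'$ span different rays, then $E^{\{\chi\}}_\nu$ and $E^{\{\chi'\}}_\nu$ are coprime in the factorial ring $R$. If $S$ has no exceptional elements, then $E^S_\nu$ is coprime to every $1-q^{2k}w_\alpha$ and to every nonzero element of $\Bbbk$.
\end{lemma}

\begin{proof}
For $\chi\neq0$, each irreducible factor of $1-q^kw_\chi$ is a cyclotomic polynomial in a monomial whose exponent is proportional to $(k,\chi)$. This proves the first claim for non-proportional $\chi,\chi'$. For opposite rays one of the two products is empty. A common factor of $E^{\{\chi\}}_\nu$ and $1-q^{2k}w_\alpha$ forces $\chi=c\alpha$ with $2ck$ odd. Since $2c=\ha{\chi,\alpha^\vee}$ is an integer, it is odd.
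\end{proof}

\subsection{Demazure operators.}\label{sec:dem}
For $k\in\frac12\Z$ put $w_{\chi+k\delta}=q^{2k}w_\chi$, and regard $\chi+k\delta$ as the function $\eta\mapsto\ha{\chi,\eta}+k$ on $\Pm^\vee\otimes\mathbb R$. The extended affine Weyl group $\widehat W=\{D_\nu\sigma\}$ acts compatibly on $R$, on these functions and on points, with $D_\nu\eta=\eta-\nu$. An affine root $a=\alpha+k\delta$, $k\in\Z$, is positive if it is positive on the alcove $C=\{\eta: 0<\ha{\alpha,\eta}<1\text{ for all }\alpha>0\}$. It defines a reflection $\sigma_a$ and an operator
$$
\partial_a=(1-w_{-a})^{-1}(1-w_{-a}\sigma_a)
$$
on $R$. One has $x\partial_ax^{-1}=\partial_{xa}$ and $\partial_{-a}=\partial_a\sigma_a$. Given a reduced expression $x=\sigma_{a_1}\cdots\sigma_{a_l}\pi$, with $a_j$ simple affine roots and $\pi$ of length zero, set
\begin{equation}\label{eq:Tx}
\Ts_x=\partial_{-a_1}\cdots\partial_{-a_l}\pi=\partial_{b_1}\cdots\partial_{b_l}\,x,\qquad b_j=\sigma_{a_1}\cdots\sigma_{a_{j-1}}a_j.
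\end{equation}
The $b_j$ are the positive affine roots whose walls separate $C$ from $xC$, in the order in which the corresponding gallery crosses them.

We use the standard properties of these operators \cite{KK90}. The operators $\partial_{-a}$, for $a$ simple, are idempotent and satisfy the braid relations, so $\Ts_x$ depends only on $x$. The operator
$$
\eb=\Ts_{\sigma_0}=\sum_{\sigma\in W}\sigma\circ\prod_{\alpha>0}(1-w_\alpha)^{-1}
$$
projects $R$ onto $R^W$. The algebra $\Hc$ generated by $R$, $\widehat W$ and all $\partial_a$ equals $\sum_xR\,\Ts_x$. We also use that the Bruhat order on the double cosets $WD_\mu W$ is the dominance order on dominant $\mu$.

For $h\in\Hc$, write $\eb h=\sum g_{\nu,\sigma}D_\nu\sigma$ and put $[h]=\sum g_{\nu,\sigma}D_\nu\in\D_\loc$. Then $[h]$ acts on $R^W$ as $\eb h$ does. By linear independence of characters, an element of $\D_\loc$ is determined by its action on $R^W$; in particular $[h]$ is $W$-invariant. Let $\mathcal I$ be the Iwahori subgroup and $Z_x$ the Bott--Samelson variety of $x$. By the fixed point formula, $[f\Ts_x]$ is the direct image in $\mathrm{Gr}_G$ of the class that $f\in R$ defines on $G[[z]]\times^{\mathcal I}Z_x$. Hence
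\begin{equation}\label{eq:HinA}
[\Hc]\subset\A_{G,F,0}.
\end{equation}

Let $\mu$ be dominant. The walls separating $C$ from $D_\mu C$ are the $\alpha+k\delta$ with $\alpha>0$ and $0\le k<\ha{\alpha,\mu}$. Thus lengths of dominant translations add, $D_\mu$ is the shortest element of $D_\mu W$, and $D_\mu\sigma_0$ is the longest element of $WD_\mu W$. It follows that $\Ts_\mu:=\Ts_{D_\mu}$ preserves $R^W$, and that the operators $\Oc_\mu=[\Ts_\mu]$ satisfy
$$
\Oc_\mu\Oc_{\mu'}=\Oc_{\mu+\mu'}.
$$
Expanding \eqref{eq:Tx} shows that $\Oc_\mu$ has type $\mu$ and symbol $1$.

\subsection{A basis of monopole operators.}\label{sec:basis}
Let $S$ be a finite $W$-invariant multiset of characters of $T\times F$ that are nontrivial on $T$. It need not come from a representation. For points $\eta,\eta'$ put
$$
E(\eta,\eta')=\prod_c(1-w_{-c}),
$$
where $c$ runs over the elements of $S+(\frac12+\Z)\delta$ with $c(\eta)<0\le c(\eta')$. Then $E(0,-\nu)=E^S_\nu$ and $x(E(\eta,\eta'))=E(x\eta,x\eta')$ for $x\in\widehat W$. Moreover,
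\begin{equation}\label{eq:triangle}
E(\eta,\eta'')\ \text{ divides }\ E(\eta,\eta')E(\eta',\eta''),
\end{equation}
with equality if $\eta'$ lies on the segment from $\eta$ to $\eta''$.

Fix a dominant $\mu$ and a generic point $\eta_0\in C$ close to $0$, so that $|\ha{\chi,\eta_0}|<\frac12$ for $\chi\in S$. The segment from $\eta_0$ to $\eta_0-\mu$ first crosses the walls $\alpha>0$ with $\ha{\alpha,\mu}>0$. It then crosses the walls $\alpha+k\delta$ with $0<k<\ha{\alpha,\mu}$. Call the latter $b_1,\dots,b_r$, let $\eta_1,\dots,\eta_r$ be the crossing points, and put $\eta_{r+1}=\eta_0-\mu$. For $f\in R^{\St_\mu}$ define
$$
A^S_{\mu,f}=\Big[\,f\prod_{\ha{\alpha,\mu}>0}(-w_\alpha)\cdot E(\eta_0,\eta_1)\,\partial_{b_1}E(\eta_1,\eta_2)\cdots\partial_{b_r}E(\eta_r,\eta_{r+1})\,D_\mu\Big].
$$

\begin{lemma}\label{lem:basis}
The operator $A^S_{\mu,f}$ has type $\mu$ and symbol $fE^S_\mu$. Its coefficient of $D_\nu$ lies in $E^S_\nu R_\loc$ for every $\nu$.
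\end{lemma}

\begin{proof}
Let $\tau C$, with $\tau\in W$, be the alcove reached after the walls through $0$ have been crossed. The rest of the segment gives a reduced expression of $\tau^{-1}D_\mu$. This is a shortest element of $WD_\mu W$, because the walls $b_j$ strictly separate $0$ from $-\mu$.

Expand each $\partial_{b_j}$ into its two terms. A summand that uses at least one reflection corresponds to a proper subword, so it lies in a smaller double coset. The remaining summand is $gD_\mu$, where
$$
g=fE^S_\mu\prod_{\ha{\alpha,\mu}>0}(-w_\alpha)\prod_{j}(1-w_{-b_j})^{-1}
$$
is $\St_\mu$-invariant. By the Weyl character formula for $\St_\mu$, the coefficient of $D_\mu$ in $[gD_\mu]$ is $g\prod_{\ha{\alpha,\mu}>0}(1-w_\alpha)^{-1}=fE^S_\mu/d_\mu$.

For the last claim, let $\Hc(\eta,\eta')$ be the set of $\sum h_xx\in\Hc$ with $h_x\in E(\eta,x\eta')R_\loc$ for all $x\in\widehat W$. By \eqref{eq:triangle}, $\Hc(\eta,\eta')\Hc(\eta',\eta'')\subset\Hc(\eta,\eta'')$. We have
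$$
E(\eta_j,\eta_{j+1})\in\Hc(\eta_j,\eta_{j+1}),\qquad\partial_{b_j}\in\Hc(\eta_j,\eta_j),\qquad D_\mu\in\Hc(\eta_{r+1},\eta_0),
$$
while $\eb$ and $R$ lie in $\Hc(\eta_0,\eta_0)$. So the whole product lies in $\Hc(\eta_0,\eta_0)$. Finally, $E(\eta_0,D_\nu\sigma\eta_0)=E^S_\nu$.
\end{proof}

Let $\A_S\subset\A_{G,F,0}$ be the span of all $A^S_{\mu,f}$. It is a free $\Bbbk[\Pm_F]$-module, with a basis obtained by letting $f$ run over the $\St_\mu$-orbit sums in $\Bbbk[\Pm]$. Restriction to a subtorus of $F$ sends this basis to the corresponding basis for the restricted multiset.

\begin{prop}\label{prop:basis}
We have $\A_{G,F,N}=\A_{S(N)}$. In particular, $\A_{G,F,0}=[\Hc]$.
\end{prop}

\begin{proof}
Put $S=S(N)$, and suppose first that $S$ has no exceptional elements. Let $\mathscr B$ be the set of elements of $\A_{G,F,0}$ with $h_\nu\in E^S_\nu R_\loc$ for all $\nu$. It contains both $\A_{G,F,N}$ and $\A_S$. If $\mu$ is maximal in the support of an element of $\mathscr B$, then $d_\mu h_\mu\in E_\mu^SR^{\St_\mu}$, by Proposition \ref{prop:bfn}(2) for $N=0$ and Lemma \ref{lem:coprime}. So Lemma \ref{lem:compare} gives $\A_{G,F,N}=\mathscr B=\A_S$.

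In general, apply this to $F\times\C^\times$, with $\C^\times$ scaling $N$, and restrict to $F$. We obtain $\A_S\subset\A_{G,F,N}$. Equality follows from Proposition \ref{prop:bfn}(2) and Lemmas \ref{lem:compare} and \ref{lem:basis}.
\end{proof}

\section{Quantum upper bounds}

Let $\Lambda$ be a lattice with an integral skew form. As in \cite[Section 3]{SS}, the quantum torus $\Tb_\Lambda$ has a $\Bbbk$-basis $Y_v$, $v\in\Lambda$, with $(-q)^{(v,v')}Y_vY_{v'}=Y_{v+v'}$. The quantum dilogarithm $\Psi(X)\in1+X\Q(q)[[X]]$ is determined by $\Psi(q^2X)=(1-qX)\Psi(X)$. Mutation in direction $e$ acts through conjugation by $\Psi(Y_{-e})$. For $n=(e,v)$ we have
\begin{equation}\label{eq:mut}
\Psi(Y_{-e})Y_v\Psi(Y_{-e})^{-1}=
\begin{cases}
\prod_{k=1}^{n}(1-q^{1-2k}Y_{-e})\,Y_v,&n\ge0,\\[2pt]
\prod_{k=1}^{-n}(1-q^{2k-1}Y_{-e})^{-1}\,Y_v,&n<0.
\end{cases}
\end{equation}
Let $\Lb_{\{e\}}\subset\Tb_\Lambda$ be the subalgebra of elements that remain in $\Tb_\Lambda$ after this conjugation. Call a coset $v+\Z e$ an \emph{$e$-string}. By \eqref{eq:mut}, an element lies in $\Lb_{\{e\}}$ if and only if its part $b(Y_{-e})Y_v$ on each $e$-string satisfies
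\begin{equation}\label{eq:string}
\prod_{k=1}^{-(e,v)}(1-q^{2k-1}Y_{-e})\ \text{ divides }\ b(Y_{-e}).
\end{equation}

\begin{defn}
Let $\Pi$ be a finite multiset of nonzero vectors in $\Lambda$. Its \emph{upper bound} $\Ub_\Pi$ is the algebra of elements of $\Tb_\Lambda$ that remain in $\Tb_\Lambda$ after conjugation by $\prod_{e\in\Pi\cap\rr}\Psi(Y_{-e})$, for every ray $\rr\subset\Lambda\otimes\mathbb R$.
\end{defn}

A \emph{seed} is a linearly independent set $\Pi\subset\Lambda$. Its \emph{universally Laurent algebra} $\Lb_\Pi$ consists of the elements of $\Tb_\Lambda$ that remain Laurent polynomials after every finite sequence of mutations. By \cite[Theorem 5.1]{BZ05}, see also \cite[Section 3.1]{SS}, for a seed we have
\begin{equation}\label{eq:BZ}
\Lb_\Pi=\bigcap_{e\in\Pi}\Lb_{\{e\}}=\Ub_\Pi.
\end{equation}
The cited theorem concerns compatible pairs, and our setting reduces to it as follows. Choose functionals $\ell_e\colon\Lambda\to\Q$ dual to $\Pi$. Enlarge $\Lambda$ to $\Lambda'=\Lambda\oplus\bigoplus_{e\in\Pi}\Z\xi_e$, with $(v,\xi_e)=\ell_e(v)$ and $(\xi_e,\xi_{e'})=0$, and adjoin a suitable root of $-q$. The $\xi_e$ and a basis of the orthogonal complement of $\Pi$ form a basis of $\Lambda'$ compatible with $\Pi$. Mutations preserve the grading by $\Lambda'/\Lambda$, and \eqref{eq:BZ} is the part of degree zero.

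\section{Pure gauge theories and the Whittaker kernel}\label{sec:pure}

\subsection{The Toda seed of a reductive group.}
Let $\Lambda=(\Pm\oplus\Pm_F)\oplus\Pm^\vee$. Write its elements as $p_\chi+x_\nu$, and define the skew form by $(p_\chi,x_\nu)=\ha{\chi,\nu}$ and $(p_\chi,p_{\chi'})=(x_\nu,x_{\nu'})=0$. We identify $\Tb_\Lambda$ with $\D$ by
$$
Y_{p_\chi}=w_\chi,\qquad Y_{x_\nu}=q^{\ha{\rho,\nu}}D_\nu.
$$
The vectors
$$
e_{s_i}=x_{-\alpha_i^\vee},\qquad e_{t_i}=p_{\alpha_i}+x_{\alpha_i^\vee}
$$
form a seed, and we write $\Lb_{G,F,0}$ for its universally Laurent algebra. Note that
\begin{equation}\label{eq:Yst}
Y_{-e_{s_i}}=qD_{\alpha_i^\vee},\qquad Y_{-e_{t_i}}=q\,w_{-\alpha_i}D_{-\alpha_i^\vee}.
\end{equation}

\begin{theorem}\label{thm:pure}
There is an isomorphism of $\Bbbk[\Pm_F]$-algebras $\Phi\colon\A_{G,F,0}\to\Lb_{G,F,0}$. It sends $\Oc_\mu$ to $D_\mu$, and it sends an element of type $\mu$ with symbol $f$ to $fD_\mu$ plus terms supported strictly below $\mu$.
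\end{theorem}

Both algebras are obtained from the case of trivial $F$ by tensoring with $\Z[\Pm_F]$. So for the rest of this section $F$ is trivial and is dropped from the notation.

We will need the fundamental weights $\varpi_i$, which may not lie in $\Pm$. Put $\Pm'=\Pm+\sum\Z\varpi_i$ and $\Bbbk'=\Z[q^{\pm1/n_0}]$, where $n_0$ is even and $n_0\ha{\Pm',\Pm^\vee}\subset\Z$. Let $\Kb=\Frac\Bbbk'$. The operators of Section \ref{sec:dem} act on $R'=\Bbbk'[\Pm']$. Let $\Hc'$ be generated by $\Hc$ and $R'$, and put $\A'=[\Hc']\supset\A_{G,0}$. In Sections \ref{sec:kernel}--\ref{sec:mutations}, a weight means an element of $\Pm'$.

\subsection{The Whittaker kernel.}\label{sec:kernel}
Call a set of weights \emph{bounded above} if it lies in finitely many cones $\la-\Qm_+$, and similarly for coweights. Let $\Dh$ be the ring of formal sums
$$
B=\sum_{\kappa}w_\kappa a_\kappa,
$$
where each $a_\kappa$ is a finite $\Kb$-linear combination of the $D_\nu$, and the $\kappa$ and $\nu$ that occur are bounded above. The set of $\kappa$ with $a_\kappa\neq0$ is the \emph{$w$-support} of $B$. Expanding denominators in the $w_{-\alpha}$, $\alpha>0$, embeds $\A'$ in $\Dh$ with coefficients in $\Bbbk'$. The ring $\Dh$ acts on series in the $w_\la$ whose exponents are bounded above.

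Write $a_\kappa(\la)$ for the value of $a_\kappa$ at $D_\nu=q^{2\ha{\la,\nu}}$. For dominant $\la$, let $m_\la$ be the sum of $w_\kappa$ over $\kappa\in W\la$. We will repeatedly use the following remark.

\begin{lemma}\label{lem:deep}
Fix $B\in\Dh$ and $\kappa$. If all $\la_i$ are large enough, the coefficient of $w_{\la+\kappa}$ in $Bm_\la$ is $a_\kappa(\la)$. These values determine $a_\kappa$.
\end{lemma}

\begin{proof}
For $\sigma\ne1$ the height of $\la-\sigma\la$ is at least $\min\la_i$. Since the $w$-support is bounded above, $w_{\sigma\la}$ does not contribute when this is large. The second claim is linear independence of characters.
\end{proof}

For dominant $\la$, let $R_{\le\la}$ be the $\Kb$-span of the $w_\kappa$ with $\sigma\kappa\le\la$ for all $\sigma\in W$. For $a=\alpha+k\delta$ and $n=\ha{\kappa,\alpha^\vee}$,
$$
\partial_aw_\kappa=\sum_{j=0}^nw_{\kappa-ja}\quad(n\ge0),\qquad\quad\partial_aw_\kappa=-\sum_{j=1}^{-n-1}w_{\kappa+ja}\quad(n<0).
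$$
So $\widehat W$ and all $\partial_a$ preserve $R_{\le\la}$. Given a dominant coweight $\omega$ and $g\in R_{\le\la}$, let $g^\omega$ be the sum of the terms of $g$ with $\ha{\kappa,\omega}=\ha{\la,\omega}$. For $\alpha>0$ we have
\begin{equation}\label{eq:face}
(\partial_ag)^\omega=\partial_a(g^\omega)\ \text{ if }\ha{\alpha,\omega}=0,\qquad(\partial_ag)^\omega=g^\omega\ \text{ if }\ha{\alpha,\omega}>0.
\end{equation}
To see the second formula, compare pairings with $\omega$. If $n\ge0$, the terms with $j>0$ are strictly below $w_\kappa$. If $n<0$, then $w_\kappa$ and all terms of $\partial_aw_\kappa$ are strictly below $w_{\sigma_\alpha\kappa}\in R_{\le\la}$.

When a simple root $\alpha_i$ is fixed, we write
$$
u=w_{-\alpha_i},\qquad y=w_{-\alpha_i}D_{-\alpha_i^\vee},\qquad\mathsf d=D_{\alpha_i^\vee/2}.
$$
Then $yu=q^4uy$, and conjugation by $\mathsf d$ multiplies both $u$ and $y$ by $q^{-2}$. The \emph{$i$-th edge} of a series with $w$-support in $-\Qm_+$ is its part with $w$-support in $\Z\alpha_i$. Taking the $i$-th edge is multiplicative.

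\begin{lemma}\label{lem:edge}
For dominant $\mu$, the $w$-support of $\Oc_\mu$ lies in $-\Qm_+$, and its part of $w$-degree zero is $D_\mu$. With $n=\ha{\alpha_i,\mu}$, its $i$-th edge is
$$
\Oc_{\mu,i}=\big((1-u)^{-1}(1-y)\,\mathsf d\big)^n\,\mathsf d^{-n}D_\mu.
$$
\end{lemma}

\begin{proof}
By \eqref{eq:Tx}, $\Oc_\mu m_\la=\partial_{b_1}\cdots\partial_{b_l}D_\mu m_\la\in R_{\le\la}$, and each $b_j$ has positive finite part. By \eqref{eq:face} with $\omega$ strictly dominant, the coefficient of $w_\la$ is $q^{2\ha{\la,\mu}}$. Lemma \ref{lem:deep} gives the first two claims.

Now take $\omega$ orthogonal to $\alpha_i$ and to no other simple root, and take $\la$ strictly dominant. Parallel walls are crossed in their natural order, so \eqref{eq:face} gives
$$
(\Oc_\mu m_\la)^\omega=\partial_{\alpha_i}\partial_{\alpha_i+\delta}\cdots\partial_{\alpha_i+(n-1)\delta}D_\mu\,g=(\partial_{\alpha_i}\mathsf d)^n\,\mathsf d^{-n}D_\mu\,g,\qquad g=w_\la+w_{\sigma_{\alpha_i}\la}.
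$$
Both $\mathsf d^{-n}D_\mu$ and $\partial_{\alpha_i}\mathsf d$ preserve $\sigma_{\alpha_i}$-invariants. On these, $\partial_{\alpha_i}\mathsf d$ acts as $(1-u)^{-1}(\mathsf d-u\mathsf d^{-1})=(1-u)^{-1}(1-y)\mathsf d$. Apply Lemma \ref{lem:deep} again.
\end{proof}

\begin{prop}\label{prop:kernel}
There is a unique series $\Kc=\sum_{\gamma\in\Qm_+}w_{-\gamma}k_\gamma$ with $k_0=1$ such that
$$
\Oc_\mu\Kc=\Kc D_\mu\quad\text{for all dominant }\mu.
$$
Each $k_\gamma$ is a polynomial in the $D_{-\alpha_j^\vee}$ over $\Q(q)$. The $i$-th edge of $\Kc$ is
$$
\Kc_i=\mathcal M_i\,\Psi(Y_{-e_{t_i}}),\qquad\mathcal M_i=\sum_{l\ge0}u^l\prod_{j=1}^l\frac{1-q^{2j}y}{1-q^{-2j}}.
$$
\end{prop}

\begin{proof}
Fix a strictly dominant $\mu_0$. In $w$-degree $-\gamma$, the equation $\Kc=\Oc_{\mu_0}\Kc D_{\mu_0}^{-1}$ expresses $(1-q^{-2\ha{\gamma,\mu_0}})k_\gamma$ through the $k_{\gamma'}$ with $\gamma'<\gamma$. So it has a unique solution. The solution has the stated form because $\Oc_{\mu_0}$ has type $\mu_0$. For any dominant $\mu$, the series $\Kc^{-1}\Oc_\mu\Kc$ commutes with $D_{\mu_0}$ and has $w$-support in $-\Qm_+$. It therefore equals its part of $w$-degree zero, which is $D_\mu$.

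The same recursion shows that the $i$-th edge of $\Kc$ is determined by the equation $\Oc_{\mu_0,i}\Kc_i=\Kc_iD_{\mu_0}$. As $\mathsf d^{-n}D_{\mu_0}$ commutes with $u$ and $y$, it suffices to check that the proposed series satisfies
$$
(1-y)\,\mathsf d\Kc_i\mathsf d^{-1}=(1-u)\Kc_i.
$$
By \eqref{eq:Yst}, $\Psi(Y_{-e_{t_i}})=\phi(y)$, where $\phi(q^2y)=(1-q^2y)\phi(y)$. So $\Kc_i=\sum_lc_lu^l\phi(q^{2l}y)$ with $c_l=\prod_{j=1}^l(1-q^{-2j})^{-1}$. Both sides of the identity equal
$$
\sum_{l\ge0}c_lu^l\,(q^{-2l}-q^{2l}y)\,\phi(q^{2l-2}y).\qedhere
$$
\end{proof}

We define the (inverse) Whittaker transform by
$$
\Phi(A)=\Kc^{-1}A\Kc\in\Dh.
$$
It is injective and multiplicative. Write $\Kc=\sum_{\beta\in\Qm_+^\vee}K_\beta D_{-\beta}$, where the $K_\beta$ are power series in the $w_{-\alpha_j}$. Comparing coefficients of $D_\mu$ in $\Oc_\mu\Kc=\Kc D_\mu$ gives
\begin{equation}\label{eq:K0}
K_0^{-1}D_\mu K_0=d_\mu D_\mu\qquad(\mu\text{ dominant}).
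\end{equation}
Consequently $A$ and $\Phi(A)$ have the same maximal elements $\mu$ in their supports. For such a dominant $\mu$, the coefficient of $D_\mu$ in $\Phi(A)$ is $d_\mu h_\mu$.

For dominant $\la$ put $\Wc_\la=\Kc w_\la$. We claim that $\Wc_\la$ is a $W$-invariant polynomial of the form $m_\la+\sum_{\kappa<\la}c_\kappa m_\kappa$. Indeed, $\Oc_{\mu_0}$ is triangular on $R^W_{\le\la}$ in the basis $m_\kappa$, and the eigenvalue $q^{2\ha{\la,\mu_0}}$ occurs only once. So there is an eigenvector of this form. Its image under $\Kc^{-1}$ is an eigenvector of $D_{\mu_0}$ with leading term $w_\la$, hence equals $w_\la$.

Thus the $\Wc_\la$, which are the $q$-Whittaker polynomials, form a basis of $\Kb[\Pm']^W$. Let $A\in\A'$ and $\Phi(A)=\sum w_\kappa a_\kappa$. Expanding $A\Wc_\la$ in this basis and applying $\Kc^{-1}$, we find that for dominant $\la$
\begin{equation}\label{eq:pieri}
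A\Wc_\la=\sum_\kappa a_\kappa(\la)\Wc_{\la+\kappa},\qquad\text{with }a_\kappa(\la)=0\text{ unless }\la+\kappa\text{ is dominant}.
\end{equation}

\subsection{Finiteness and integrality.}
Let $\nabla=\prod_{a>0}(1-w_{-a})\in\Z[\Pm][[q^{-2}]]$, the product being over the positive affine roots. Define a symmetric $\Kb$-bilinear form on $\Kb[\Pm']$ by
$$
\{f,g\}=\CT(fg\nabla)\in\Q((q^{-1/n_0})),
$$
where $\CT$ takes the constant term in $w$.

For a simple affine root $a$, write $\nabla=(1-w_{-a})\nabla_a$. As a formal sum of monomials $q^kw_\kappa$, the series $\nabla_a$ is $\sigma_a$-invariant, and $\CT$ is invariant under $\widehat W$. For $f,g\in R'$ it follows that
$$
\{\partial_{-a}f,g\}=\CT(\sigma_a(f)\,g\,\nabla_a)-\CT(w_{-a}fg\,\nabla_a)
$$
is symmetric in $f$ and $g$. Elements of length zero preserve $\nabla$. Hence the adjoint of $\Ts_x$ is $\Ts_{x^{-1}}$, and multiplication operators are self-adjoint. So each $h\in\Hc'$ has an adjoint $h^*\in\Hc'$, and on $W$-invariants the adjoint of $A=[h]$ is $A^*=[h^*]\in\A'$.

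The inverse of the longest element of $WD_\mu W$ is the longest element of $WD_{\mu^*}W$, so $\Oc_\mu^*=\Oc_{\mu^*}$. Comparing eigenvalues, $\{\Wc_\la,\Wc_\kappa\}=0$ unless $\kappa=\la^*$. At $q^{-1}=0$ the form pairs irreducible characters perfectly with their duals. It is therefore nondegenerate on $\Kb[\Pm']^W$, and $\{\Wc_\la,\Wc_{\la^*}\}\ne0$.

\begin{prop}\label{prop:finite}
For $A\in\A'$, the $w$-support of $\Phi(A^*)$ is the image under $\sigma_0$ of that of $\Phi(A)$. In particular, $\Phi(A)$ is a finite sum.
\end{prop}

\begin{proof}
Write $\Phi(A^*)=\sum w_\kappa a'_\kappa$. If $\la$ and $\la+\kappa$ are dominant, computing $\{A\Wc_\la,\Wc_{(\la+\kappa)^*}\}$ in two ways by \eqref{eq:pieri} gives
$$
a_\kappa(\la)\,\{\Wc_{\la+\kappa},\Wc_{(\la+\kappa)^*}\}=a'_{\sigma_0\kappa}\big((\la+\kappa)^*\big)\,\{\Wc_\la,\Wc_{\la^*}\}.
$$
So $a_\kappa=0$ if and only if $a'_{\sigma_0\kappa}=0$. Both $w$-supports are bounded above, and $\sigma_0$ reverses the order. Hence they are finite.
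\end{proof}

\begin{lemma}\label{lem:raise}
Let $\mu$ be strictly dominant, and let $\la$ be a weight with all $\la_i\in\{0,1\}$. Then $\Phi([\Ts_\mu w_\la])=D_\mu w_\la$.
\end{lemma}

\begin{proof}
Put $A=[\Ts_\mu w_\la]$. Since $\mu$ is strictly dominant, $\eb\Ts_\mu=\Ts_\mu$. So $Am_\kappa=\Ts_\mu(w_\la m_\kappa)$ lies in $R_{\le\kappa+\la}$, and by \eqref{eq:face} its coefficient of $w_{\kappa+\la}$ is $q^{2\ha{\kappa+\la,\mu}}$. By Lemma \ref{lem:deep}, $A$ equals $D_\mu w_\la$ plus terms of $w$-degree less than $\la$. The same then holds for $\Phi(A)$.

On the other hand, $A^*m_\kappa$ lies in $\eb(w_\la R_{\le\kappa})$. Put $\rho_0=\sum\varpi_i$, and let $w_{\kappa'}\in R_{\le\kappa}$. By the Weyl character formula, $\eb(w_{\kappa'+\la})$ is zero or, up to sign, the irreducible character of highest weight $\sigma(\kappa'+\la-\rho_0)-\rho_0$ for some $\sigma\in W$. Since $\la-\rho_0$ is antidominant, this weight is at most
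$$
\kappa+\sigma_0(\la-\rho_0)-\rho_0=\kappa+\sigma_0\la.
$$
So $A^*$ and $\Phi(A^*)$ have $w$-support in $\sigma_0\la-\Qm_+$. By Proposition \ref{prop:finite}, $\Phi(A)$ has $w$-support in $\la+\Qm_+$. Only the leading term survives.
\end{proof}

\begin{prop}\label{prop:integral}
We have $\Phi(\A_{G,0})\subset\D$.
\end{prop}

\begin{proof}
Consider the pairs $(\la,\nu)\in\Pm'\oplus\Pm^\vee$ for which $\Kc w_\la D_\nu\Kc^{-1}$ has coefficients in $\Bbbk'$. Such a series is $w_\la D_\nu$ plus terms of lower $w$-degree, so its inverse also has coefficients in $\Bbbk'$. These pairs therefore form a subgroup. It contains $(0,\mu)$ for dominant $\mu$, as well as the pairs of Lemma \ref{lem:raise}. So it is the whole group.

Now let $A\in\A_{G,0}$, and write $\Phi(A)=\sum c_{\la,\nu}w_\la D_\nu$, a finite sum. Then $A=\sum c_{\la,\nu}\Kc w_\la D_\nu\Kc^{-1}$ has coefficients in $\Bbbk'$. Descending induction on $\la$ gives $c_{\la,\nu}\in\Bbbk'$. Since $\Kc$ is defined over $\Q(q)$ and has $w$-support in $\Pm$, all $\la$ that occur lie in $\Pm$, and $c_{\la,\nu}\in\Bbbk'\cap\Frac\Bbbk=\Bbbk$.
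\end{proof}

\subsection{Laurentness under mutations.}\label{sec:mutations}

\begin{prop}\label{prop:into}
We have $\Phi(\A_{G,0})\subset\Lb_{G,0}$.
\end{prop}

\begin{proof}
Let $A\in\A_{G,0}$. By \eqref{eq:BZ} it suffices to check \eqref{eq:string} for each $e_{s_i}$ and each $e_{t_i}$. We may do so over $\Kb$, because the divisor in \eqref{eq:string} has invertible extreme coefficients.

\emph{Direction $e_{s_i}$.} We may assume that the support of $A$ lies in one coset of the coroot lattice, as it does for the elements $A^\varnothing_{\mu,f}$. Then each $a_\kappa$ is a monomial times a Laurent polynomial in the $D_{\alpha_j^\vee}$. Let $0\le k<-\kappa_i$. By \eqref{eq:pieri}, $a_\kappa(\la)=0$ whenever $\la=\sum\la_j\varpi_j$ is dominant and $\la_i=k$. So $a_\kappa$ is divisible by $\prod_{k=0}^{-\kappa_i-1}(1-q^{-2k}D_{\alpha_i^\vee})$. Moving this product to the left of $w_\kappa$ turns it into $\prod_{k=1}^{-\kappa_i}(1-q^{2k-1}Y_{-e_{s_i}})$. Since $(e_{s_i},p_\kappa)=\kappa_i$, this is \eqref{eq:string}.

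\emph{Direction $e_{t_i}$.} Choose a dominant coweight $\omega$ orthogonal to $\alpha_i$ and to no other simple root. Give $w_\kappa D_\nu$ the degree $-\ha{\kappa,\omega}$; degrees in any element of $\Dh$ are bounded below. Let $\mathcal C$ be the ring of series $\sum_{l\ge0}u^l\theta_l(y)$ with $\theta_l\in\Kb[y]$. Call an element of $\Dh$ \emph{tame} if each of its homogeneous components is a finite sum of products $w_\kappa D_\nu c$ with $c\in\mathcal C$.

Monomials normalize $\mathcal C$, so tame elements form a ring. A tame element has finitely many terms on each $e_{t_i}$-string. A homogeneous element that involves only finitely many $D_\nu$ is tame, because its $w$-support lies in finitely many sets $\kappa-\Z_{\ge0}\alpha_i$. In particular $A$ is tame. So are $\mathcal M_i^{\pm1}\in\mathcal C$.

Put $\mathcal N=\Kc\Kc_i^{-1}$. Its decomposition by degree has the form $1+N_1+N_2+\cdots$. By Lemma \ref{lem:edge}, we likewise have $\Oc_\omega D_\omega^{-1}=1+O_1+O_2+\cdots$. Since $D_\omega$ commutes with $\Kc_i$, we have $\Oc_\omega\mathcal N=\mathcal ND_\omega$, that is,
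$$
(1-q^{-2n})N_n=\sum_{k=1}^nq^{-2(n-k)}O_kN_{n-k},\qquad N_0=1.
$$
By induction, each $N_n$ involves finitely many $D_\nu$. So $\mathcal N^{\pm1}$ are tame. By Proposition \ref{prop:kernel},
$$
\Psi(Y_{-e_{t_i}})\,\Phi(A)\,\Psi(Y_{-e_{t_i}})^{-1}=\mathcal M_i^{-1}\mathcal N^{-1}A\,\mathcal N\mathcal M_i.
$$
The left side is supported on finitely many $e_{t_i}$-strings, and the right side is tame. So both are finite sums.
\end{proof}

\subsection{Isomorphism with the pure Coulomb branch.}

\begin{lemma}\label{lem:top}
Let $B=\sum b_\nu D_\nu\in\Lb_{G,0}$, and let $\mu$ be maximal in its support. Then $\mu$ is dominant and $b_\mu\in R^{\St_\mu}$.
\end{lemma}

\begin{proof}
Fix $i$ and put $n=\ha{\alpha_i,\mu}$. We must show that $n\ge0$, and that $b_\mu$ is $\sigma_{\alpha_i}$-invariant if $n=0$. Discard all terms of $B$ outside $\mu-\Z_{\ge0}\alpha_i^\vee$. The result still lies in $\Lb_{\{e_{s_i}\}}\cap\Lb_{\{e_{t_i}\}}$.

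To each exponent $v=p_\la+x_\nu$ occurring in $B$ attach the point
$$
(\xi,\zeta)=\big(-(e_{s_i},v),\,-(e_{t_i},v)\big)=\big(-\la_i,\ \la_i-\ha{\alpha_i,\nu}\big).
$$
Then $\xi+\zeta\ge-n$, with equality exactly for the terms of $b_\mu D_\mu$. A step along an $e_{s_i}$-string fixes $\xi$ and changes $\zeta$ by $2$. So by \eqref{eq:string}, a string with $\xi>0$ that meets $B$ contains two terms whose values of $\zeta$ differ by at least $2\xi$. The same holds for $e_{t_i}$-strings with $\xi$ and $\zeta$ exchanged.

Let $M$ be the largest of all coordinates of all these points. If $M\le0$, then $n\ge0$. Suppose $M>0$, and say that $\xi=M$ at some point; the other case is symmetric. The string through this point contains a point with $\zeta\le-M$, so again $n\ge0$. If $n=0$, the two points on this string must be $(M,-M)$ and $(M,M)$. Applying the symmetric argument to $(M,M)$, we conclude:
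\begin{equation}\label{eq:both}
\text{if $n=0$ and $M>0$, then both $(M,-M)$ and $(-M,M)$ occur.}
\end{equation}

Let $n=0$. Write $b_\mu=f+b'$, where $f$ is $\sigma_{\alpha_i}$-invariant and all monomials $w_\la$ of $b'$ have $\la_i>0$. Let $\Phi_i$ be the transform for the Levi subgroup with the single simple root $\alpha_i$. By Proposition \ref{prop:into} for this subgroup, $\Phi_i(f)D_\mu$ lies in $\Lb_{\{e_{s_i}\}}\cap\Lb_{\{e_{t_i}\}}$. It is supported in $\mu-\Z_{\ge0}\alpha_i^\vee$, with top term $fD_\mu$. After subtracting it we may assume $b_\mu=b'$. If $b'\ne0$, then $M>0$, and \eqref{eq:both} produces a monomial of $b'$ with $\la_i=-M<0$. So $b'=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pure}]
By Proposition \ref{prop:into}, $\Phi$ embeds $\A_{G,0}$ in $\Lb_{G,0}$. The statement on leading terms follows from \eqref{eq:K0}. By Lemma \ref{lem:top}, every leading term in $\Lb_{G,0}$ is that of some $\Phi(A^\varnothing_{\mu,f})$. Lemma \ref{lem:compare} gives surjectivity.
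\end{proof}

\section{Cluster description of $\A_{G,F,N}$}

\subsection{From gauge theories to seeds.}
Let $S$ be a multiset as in Section \ref{sec:basis}. Let $S^-=\{\chi_1,\dots,\chi_m\}$ consist of its antidominant elements, with multiplicity, so that $S$ is the disjoint union of the orbits $W\chi_j$. Put $\widetilde F=F\times(\C^\times)^m$, let $\upsilon_1,\dots,\upsilon_m$ be the characters of the new factors, and let $\widetilde S$ be the union of the orbits $W\chi_j+\upsilon_j$.

\begin{defn}
Let $\Pi_S$ be the multiset in $\Lambda$ consisting of the vectors $e_{s_i}$, $e_{t_i}$ and $p_{\chi_1},\dots,p_{\chi_m}$. For $S=S(N)$ we write $\Pi=\Pi_S$ and $\widetilde\Pi=\Pi_{\widetilde S}$.
\end{defn}

The set $\widetilde\Pi$ is always a seed, and the monomials $w_{\upsilon_j}$ are central in its quantum torus.

\begin{theorem}\label{thm:main}
Let $G$ be a connected reductive group, $N$ a finite-dimensional representation of $G$, and $F$ a torus acting on $N$ and commuting with $G$.
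\begin{enumerate}
\item The transform $\Phi$ restricts to an isomorphism of $\Bbbk[\Pm_F]$-algebras $\A_{G,F,N}\simeq\Ub_\Pi$.
\item If $\chi_1,\dots,\chi_m$ are linearly independent modulo the span of the roots, then $\Pi$ is a seed and
$$
\A_{G,F,N}\simeq\Lb_\Pi.
$$
\item In all cases, $\Lb_{\widetilde\Pi}$ is a free module over $\Bbbk[w_{\upsilon_1}^{\pm1},\dots,w_{\upsilon_m}^{\pm1}]$, and
$$
\A_{G,F,N}\simeq\Lb_{\widetilde\Pi}\big/(w_{\upsilon_1}-1,\dots,w_{\upsilon_m}-1).
$$
\end{enumerate}
\end{theorem}

We first rewrite the upper bound. We have $Y_{-p_\chi}=w_{-\chi}$ and $(p_\chi,x_\nu)=\ha{\chi,\nu}$. So \eqref{eq:mut} and Lemma \ref{lem:coprime} give
\begin{equation}\label{eq:U}
\Ub_{\Pi_S}=\Big\{\sum b_\nu D_\nu\in\Lb_{G,F,0}\ \Big|\ b_\nu\in E^{S^-}_\nu R\ \text{ for all }\nu\Big\}.
\end{equation}
It remains to show that $\Phi$ respects divisibility conditions of this form.

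\subsection{Matter directions and the Whittaker kernel.}
Put $R^\circ=\Frac\Bbbk\otimes_\Bbbk R_\loc$.

\begin{lemma}\label{lem:rational}
For every $\beta\in\Qm^\vee_+$, the series $J_\beta=K_\beta/K_0$ is the expansion of an element of $R^\circ$.
\end{lemma}

\begin{proof}
We may take $F$ trivial. Let $f\in(R')^W$. By Proposition \ref{prop:finite}, $\Phi(f)=\sum_\beta f_\beta D_{-\beta}$ with $f_\beta\in\Kb[\Pm']$ and $f_0=f$. The equation $f\Kc=\Kc\Phi(f)$ reads
$$
\big(f-D_{-\beta}(f)\big)J_\beta=\sum_{0\le\beta'<\beta}J_{\beta'}\,D_{-\beta'}(f_{\beta-\beta'}).
$$
Let $\mathfrak p\subset\Kb[\Pm']$ be a prime of height one that contains no $1-q^{2k}w_\alpha$. We claim that for $\beta\ne0$, some $f$ has $f-D_{-\beta}(f)\notin\mathfrak p$.

Suppose not. Invariants separate $W$-orbits, so there is $\sigma\in W$ with
$$
w_{\sigma\la-\la}\equiv q^{-2\ha{\la,\beta}}\pmod{\mathfrak p}\qquad\text{for all }\la\in\Pm'.
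$$
Since $\beta\ne0$, we have $\sigma\ne1$. Since $\mathfrak p$ has height one, $\sigma-1$ has rank one, so $\sigma=\sigma_\alpha$ for a root $\alpha$. Taking $\la$ with $\ha{\la,\alpha^\vee}=1$ gives $w_\alpha\equiv q^{2k}$ with $k\in\Z$, a contradiction.

By induction on $\beta$, the series $J_\beta$ is rational and is regular at every such $\mathfrak p$. So some product of factors $1-q^{2k}w_\alpha$ turns it into a Laurent polynomial. This polynomial lies in $\Q(q)[\Pm]$, because $J_\beta$ is a series in the $w_{-\alpha_j}$ over $\Q(q)$.
\end{proof}

\begin{prop}\label{prop:transport}
Let $S'$ be a finite multiset of antidominant characters, none of them exceptional. Let $A=\sum h_\nu D_\nu\in\A_{G,F,0}$ and $\Phi(A)=\sum b_\nu D_\nu$. Then
$$
h_\nu\in E^{S'}_\nu R_\loc\ \text{ for all }\nu\quad\Longleftrightarrow\quad b_\nu\in E^{S'}_\nu R\ \text{ for all }\nu.
$$
\end{prop}

\begin{proof}
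Let $\mathscr B$ be the set of formal sums $\sum g_\nu D_\nu$ with support bounded above and with $g_\nu\in E^{S'}_\nu R^\circ$. By Lemma \ref{lem:coprime}, the two conditions say that $A\in\mathscr B$ and that $\Phi(A)\in\mathscr B$. The product $E^{S'}_\nu D_\nu(E^{S'}_{\nu'})$ is divisible by $E^{S'}_{\nu+\nu'}$, by \eqref{eq:triangle}, which does not use $W$-invariance. So $\mathscr B$ is a ring.

Write $\Kc=K_0\mathcal J$ with $\mathcal J=\sum_\beta J_\beta D_{-\beta}$. The elements of $S'$ are antidominant, so $E^{S'}_{-\beta}=1$ for $\beta\in\Qm_+^\vee$. By Lemma \ref{lem:rational}, both $\mathcal J$ and $\mathcal J^{-1}$ lie in $\mathscr B$.

Dominant coweights generate $\Pm^\vee$. So by \eqref{eq:K0}, conjugation by $K_0$ multiplies each $D_\nu$ by a unit of $R_\loc$, and hence preserves $\mathscr B$. Therefore conjugation by $\Kc^{\pm1}$ preserves $\mathscr B$.
\end{proof}

\subsection{Proof of the main theorem.}
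We show that
\begin{equation}\label{eq:goal}
\Phi(\A_S)=\Ub_{\Pi_S}
\end{equation}
for every multiset $S$ as in Section \ref{sec:basis}.

\emph{The inclusion $\subset$.} The multiset $\widetilde S$ has no exceptional elements. So Lemma \ref{lem:basis}, Proposition \ref{prop:transport} and \eqref{eq:U} give $\Phi(\A_{\widetilde S})\subset\Ub_{\Pi_{\widetilde S}}$. Setting $w_{\upsilon_j}=1$ commutes with $\Phi$, maps $\A_{\widetilde S}$ onto $\A_S$, and preserves the conditions in \eqref{eq:U}. Hence $\Phi(\A_S)\subset\Ub_{\Pi_S}$.

\emph{The inclusion $\supset$.} Let $B=\sum b_\nu D_\nu\in\Ub_{\Pi_S}$, and let $\mu$ be maximal in its support. By Lemma \ref{lem:top}, $\mu$ is dominant and $b_\mu\in R^{\St_\mu}$. Suppose we know that $E^S_\mu$ divides $b_\mu$. Then $B$ has the same coefficient of $D_\mu$ as $\Phi(A^S_{\mu,f})$ with $f=b_\mu/E^S_\mu$, and Lemma \ref{lem:compare} finishes the proof. By Lemma \ref{lem:coprime}, it is enough to show that $E_\mu^{S\cap\rr'}$ divides $b_\mu$ for each ray $\rr'$ that pairs negatively with $\mu$. Let $\rr$ be the antidominant ray in $W\rr'$.

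Suppose first that $\rr$ contains no exceptional character. By Theorem \ref{thm:pure}, $B=\Phi(A)$ for some $A=\sum h_\nu D_\nu\in\A_{G,F,0}$. By Proposition \ref{prop:transport}, $h_\nu\in E^{S\cap\rr}_\nu R_\loc$ for all $\nu$. Since $A$ and $S$ are $W$-invariant, $h_\mu\in E^{S\cap\rr'}_\mu R_\loc$. As $b_\mu=d_\mu h_\mu$, Lemma \ref{lem:coprime} gives the required divisibility in $R$.

Otherwise, $\rr'$ is spanned by a negative root $\alpha\in2\Pm$. This root pairs evenly with every coroot, so it is a long root in a component of type $C_n$, $n\ge1$. In standard coordinates $\alpha=-2\varepsilon_j$, and $\rr$ is spanned by $-2\varepsilon_1$. Let $L$ be the standard Levi subgroup obtained by deleting the simple root $2\varepsilon_n$. Then $\rr$ and $\rr'$ are conjugate under the Weyl group of $L$. The ray $\rr$ is antidominant for $L$, and it contains no character that is exceptional for $L$.

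Let $B_L$ be the part of $B$ supported in the coset of $\mu$ modulo the coroot lattice of $L$. The conditions \eqref{eq:string} for the Toda seed of $L$ are homogeneous for this decomposition, so $B_L\in\Lb_{L,F,0}$. Its coefficients are divisible by $E_\nu^{S\cap\rr}$, and $\mu$ is maximal in its support. The argument of the first case, applied to $L$ and $B_L$, shows that $E_\mu^{S\cap\rr'}$ divides $b_\mu$. This proves \eqref{eq:goal}.

\emph{Conclusion.} Part (1) of Theorem \ref{thm:main} is \eqref{eq:goal} together with Proposition \ref{prop:basis}. The vectors $e_{s_i}$ and $e_{t_i}$ form a basis of the sum of the root and coroot lattices, so (2) follows from (1) and \eqref{eq:BZ}. For (3), \eqref{eq:BZ} and \eqref{eq:goal} give $\Lb_{\widetilde\Pi}\simeq\A_{\widetilde S}$. This is a free $\Bbbk[\Pm_{\widetilde F}]$-module, and setting $w_{\upsilon_j}=1$ sends its basis to a basis of $\A_S=\A_{G,F,N}$. \qed

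\section{Quivers with 1-cycles and other examples}

Let $\Gamma$ be a framed quiver as in \cite[Section 2.1]{SS}, now allowed to have 1-cycles. Its flavor torus is the product of the framing torus and $H^1(\Gamma,\C^\times)$. Let $\A_\Gamma$ be its quantized Coulomb branch over $\Z[q^{\pm1}]$. Let $\Pi_\Gamma$ consist of the Toda vectors of the gauge nodes and, for each arrow $a$, the vector $e_a=p_{\chi_a}$, where $\chi_a$ is the lowest weight of the corresponding summand $N_a$. This is the recipe of \cite[Definition 5.1 and Remark 5.2]{SS}. In their notation, a 1-cycle $a$ at a node $i$ of dimension $d_i$ contributes
$$
e_a=p_{i,d_i}-p_{i,1}+\upsilon(a).
$$

\begin{cor}\label{cor:quiver}
For every quiver $\Gamma$, with or without 1-cycles, $\Pi_\Gamma$ is a seed and $\A_\Gamma\simeq\Lb_{\Pi_\Gamma}$ as $\Z[q^{\pm1}]$-algebras.
\end{cor}

\begin{proof}
Modulo the roots, the weight $\chi_a$ records the boundary of the 1-chain $a$, together with the values on $a$ of cochains representing a basis of $H^1(\Gamma,\Z)$. A linear relation among the $\chi_a$ modulo the roots is thus a cycle that pairs to zero with all of $H^1(\Gamma,\Z)$, and so it vanishes. Hence $\Pi_\Gamma$ is a seed.

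The weights of $N_a$ that are nontrivial on $T$ form one Weyl orbit and have multiplicity one. The only exception is a 1-cycle at a node of dimension $1$, which has no such weights. In that case $e_a$ lies in the kernel of the skew form and imposes no condition in \eqref{eq:BZ}. Now apply Theorem \ref{thm:main}.
\end{proof}

For the Jordan quiver in dimension $2$, we have $(e_s,e_t)=(e_t,e_a)=(e_a,e_s)=2$, which is the Markov quiver. In dimension $n$ the seed has $2n-1$ vectors.

\begin{cor}
Let $N$ be a direct sum of nontrivial irreducible representations, in each of which the nonzero weights form a single Weyl orbit. Let $F$ scale the summands independently. Then $\A_{G,F,N}\simeq\Lb_\Pi$, where $\Pi$ has two vectors for each simple root and one for each summand.
\end{cor}

\begin{proof}
The $\chi_j$ are the lowest weights of the summands, and their restrictions to $F$ are linearly independent. So Theorem \ref{thm:main}(2) applies.
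\end{proof}

This covers all minuscule representations, and adjoint matter in types $A$, $D$ and $E$. For $N=0$ it identifies $K_{G[[z]]\rtimes\widetilde\C^\times}(\mathrm{Gr}_G)\otimes\Bbbk$ with the universally Laurent algebra of the Toda seed. With $C_{ij}=\ha{\alpha_j,\alpha_i^\vee}$, the skew form on the vectors $(e_{t_i};e_{s_i})$ has matrix
$$
\begin{pmatrix}C^{\mathsf t}-C&-C^{\mathsf t}\\ C&0\end{pmatrix}.
$$
This is the $Q$-system exchange matrix of \cite{DFK09}, which appears in \cite[Conjecture 1.10]{CW19}.

\begin{example}\label{ex:cubic}
Let $G=SL_2$ and $N=\mathrm{Sym}^3\C^2$, and let $F=\C^\times$ scale $N$ by the character $\upsilon$. There are two matter vectors, $p_{-3\varpi+\upsilon}$ and $p_{-\varpi+\upsilon}$. If we keep only the first, which is the lowest weight, we obtain the seed $\Pi_{S_0}$ for $S_0=\{\pm3\varpi+\upsilon\}$. By \eqref{eq:goal}, its universally Laurent algebra contains an element with leading term $E^{S_0}_{\alpha^\vee}D_{\alpha^\vee}$. This coefficient is not divisible by $E^{S(N)}_{\alpha^\vee}$. So that algebra is strictly larger than $\Phi(\A_{G,F,N})$.
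\end{example}

\end{document}
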